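\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}

\title[The Serrin problem for domains with cavities]{On the Serrin problem for domains with cavities: every shape occurs}
\author{Claude}
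\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of determining the bounded domains of $\R^n$ on which $\Delta u=-n$ has a solution with {\em locally constant} Dirichlet and Neumann data. By Serrin's theorem, the only such domains with connected boundary are balls. We prove that, for $n\geq3$, these conditions put no constraint on the shape once the boundary is allowed to be disconnected. Every smooth bounded domain, of any topology, becomes a solution after an arbitrarily small smooth perturbation and the removal of finitely many almost round cavities. The cavities can be confined to any given ball, and the constants on the original boundary can be prescribed. We also show that this statement fails in the plane, and in every dimension for solutions with a uniform lower bound. The proof rests on the construction of self-balanced clusters of Coulomb charges that imitate an arbitrary multipole.
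\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $\Om\subset\R^n$ be a bounded connected open set with smooth boundary and exterior unit normal $\nu$. We call $\Om$ a {\em Serrin domain} if there is a solution to
\begin{equation}\label{eq:prob}
\begin{dcases}
\Delta u=-n & \quad\mbox{in }\Om,\\
u\ \mbox{ and }\ \pa_\nu u\ \mbox{ are locally constant} & \quad\mbox{on }\pa\Om .
\end{dcases}
\end{equation}
If $\pa\Om$ is connected, then $\Om$ is a ball, by the theorem of Serrin \cite{Ser} (see also \cite{Wei}). The question of what happens in the presence of cavities goes back at least to Payne and Philippin \cite{PP}. Spherical shells are Serrin domains, and much of the subsequent work looks for conditions that single them out. The main result obtained by moving planes is the following.

\begin{theorem}[Reichel \cite{Rei}, Sirakov \cite{Sir}]\label{thm:sir}
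Let $u$ solve \eqref{eq:prob}. Suppose that $u=0$ on the outer component of $\pa\Om$, and that $u>0$ and $\pa_\nu u\geq0$ on all the other ones. Then $(\Om,u)$ is rotationally symmetric.
\end{theorem}

Agostiniani, Borghini and Mazzieri \cite{ABM} obtained symmetry for planar ring-shaped domains with $u=0$ on the whole boundary, assuming that $u$ has infinitely many maximum points; see \cite{ABBM} for higher dimensions. Some extra assumption is needed, because nonradial solutions bifurcate from the radial ones. This was proved by Kamburov and Sciaraffia \cite{KS} in every dimension, and in \cite{ABM} for zero Dirichlet data in the plane. More recently, Cerezo, Fern\'andez and Mira \cite{CFM} placed the planar branches in global two-parameter families, and showed that all planar ring-shaped Serrin domains are described by algebro-geometric data.

To our knowledge, all the nonradial bounded examples in the literature are diffeomorphic to a shell and have a nontrivial symmetry group. This leaves open the basic question of how much of Serrin's rigidity survives in problem \eqref{eq:prob}. For instance, one may ask whether the outer boundary must be a topological sphere, or whether it must be almost round when the cavities are small.

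\subsection{A flexibility result.}
Our main theorem says that, in dimension at least three, problem \eqref{eq:prob} is compatible with every shape and every topology.

\begin{thmx}\label{thm:A}
Let $n\geq3$ and let $D\subset\R^n$ be a bounded connected open set with smooth boundary. Let $a$ and $b$ be locally constant functions on $\pa D$, with $b$ nowhere zero. Fix a ball $B\Subset D$, an integer $k\geq2$ and $\ep>0$. Then there exist
\begin{itemize}
\item a domain $D'$, whose boundary is a normal graph over $\pa D$ of $C^k$ norm less than $\ep$,
\item finitely many cavities $\omega_1,\dots,\omega_K\Subset B$ with disjoint closures, each of which is $\ep$-close in $C^k$ to the unit ball after translation and rescaling,
\end{itemize}
such that $\Om=D'\setminus(\overline\omega_1\cup\dots\cup\overline\omega_K)$ is a Serrin domain with real analytic boundary. Moreover, the solution to \eqref{eq:prob} satisfies $u=a$ and $\pa_\nu u=b$ on $\pa D'$.
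\end{thmx}

In particular, the outer boundaries of Serrin domains are $C^\infty$-dense among all closed connected embedded hypersurfaces of $\R^n$. In $\R^3$ they can have any genus and can be knotted in any way. There are also Serrin domains with no symmetry at all. If $u$ is read as the steady temperature of a uniformly heated body, the theorem says that {\em any container, after an imperceptible deformation, can be given uniform temperature and uniform heat flux along its wall, by inserting near one point finitely many tiny beads that have the same two properties.}

\subsection{The role of the dimension and of the sign.}
The values of $u$ on the cavities in Theorem \ref{thm:A} are large and of both signs. The next result shows that neither the large negative values nor the assumption $n\geq3$ can be avoided.

\begin{thmx}\label{thm:B}
Let $D\subset\R^n$, $n\geq 2$, be a bounded domain with smooth connected boundary, and let $x_0\in D$ and $b\neq0$. Let $(\Om_k,u_k)$ be solutions to \eqref{eq:prob}, where $\Om_k$ is obtained from a domain $D_k$ by removing cavities contained in $B(x_0,\delta_k)$. Suppose that $\delta_k\to0$, that $\pa D_k\to\pa D$ in $C^3$, and that $u_k=0$, $\pa_\nu u_k=b$ on $\pa D_k$. Assume that either $n=2$, or the $u_k$ are uniformly bounded from below. Then, for some $m\in\R$, there is a solution to
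\[
-\Delta u=n+m\,\delta_{x_0}\quad\mbox{in }D,\qquad u=0,\quad \pa_\nu u=b\quad\mbox{on }\pa D .
\]
In particular $\pa D$ must be real analytic.
\end{thmx}

In the planar case no bound is assumed on the number of cavities or on their constants. Both theorems should be compared with the stability estimate of Dipierro, Poggesi and Valdinoci \cite{DPV}, where small cavities force $D'$ to be almost a ball, under a sign condition and a $C^2$ bound for $u$ on their boundary.

\subsection{A substitution algorithm.}\label{sub:alg}
From far away, a tiny cavity looks like a point charge. It can carry constant Neumann data only if the Coulomb force on that charge vanishes. On the other hand, Runge's theorem allows one to produce almost any Cauchy data on $\pa D$ with a single multipole of high order. The difficulty is therefore to imitate a given multipole by charges {\em each of which is in equilibrium}. We do this in several stages, for which we need some terminology.

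Let $n\geq3$ and $\gamma=n-2$. Let $G$ be the multiple of $|x|^{-\gamma}$ with $-\Delta G=\delta_0$, and write $U_T=G*T$. Let $H_N$ be the space of harmonic polynomials of degree at most $N$. An element $\tau\in H_N^*$ acts on harmonic functions near the origin through their Taylor polynomials. We write $\tau=\tau_0+\dots+\tau_N$ for its decomposition by degree, and $\tau^{\rm top}=\tau_N$.

\begin{definition}[Particles]
A {\em particle} of order $N$ is a functional $T(f)=\tau(f\circ g)$ on harmonic functions, where $g$ is an isometry of $\R^n$ and $\tau\in H_N^*$. It is located at $g(0)$, and $\tau$ is its {\em coefficient}. We use three kinds.
\begin{itemize}
\item A {\em charge} is $m\delta_x$ with $m\neq0$. Its {\em placement} is $x$.
\item A {\em rod} of order $N\geq1$ has $\tau=\sum_{k\leq N}t_k\pa_1^k$ with $t_N\neq0$. Thus $T(f)=\sum t_k\,\pa_e^kf(x)$, and its placement is $(x,e)\in\R^n\times\Sph^{n-1}$.
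\item A {\em multipole} has an arbitrary $\tau\in H_N^*$. Its placement is $g$.
\end{itemize}
\end{definition}

The {\em state} of a finite system of particles $T_j$, located at distinct points, is the pair $(y,c)$ formed by all the placements and all the coefficients. We set
\[
\mu(y,c)=\sum_jT_j,\qquad W(y,c)=\sum_{i<j}T_j(U_{T_i}).
\]

\begin{definition}[Rigid clusters]
A {\em cluster} is a state at which $\pa_yW=0$. A {\em flex} of a cluster is a variation $\xi$ of the placements such that $D^2W(\xi,\cdot)=0$, where the Hessian is taken in all the variables $(y,c)$. The cluster is {\em rigid} if every flex is induced by a Killing field of $\R^n$.
\end{definition}

\begin{definition}[Models]
A {\em model} for a particle of order $N$ with coefficient $\bar\tau$ is a smooth family of clusters $\sigma(\tau)$, defined for all coefficients $\tau$ of the same kind near $\bar\tau^{\rm top}$, such that $\mu(\sigma(\tau))=\tau$ on $H_N$ and $\sigma(\bar\tau^{\rm top})$ is rigid. The model is {\em axial} if it consists of rods located on the $x_1$-axis and directed along it.
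\end{definition}

The following purely electrostatic statement is the core of the paper.

\begin{thmx}\label{thm:C}
Let $n\geq3$.
\begin{itemize}
\item[$(i)$] Every rod of order $1$ has a model made of charges.
\item[$(ii)$] Every rod of order $l+1\geq2$ has an axial model made of two rods of order $l$.
\item[$(iii)$] Every multipole has a model made of rods, all of the same order.
\end{itemize}
\end{thmx}

The algorithm starts from one multipole and repeatedly replaces each particle by a very small copy of its model, until only charges are left. The charges are then opened into cavities. In the plane the charges of a cluster obey the classical identity $(\sum m_j)^2=\sum m_j^2$ (see \cite{AHKT}), so neutral clusters do not exist and $(i)$ fails.

\subsection{Comments and further directions.}
Several of our tools are borrowed. The combination of the Cauchy--Kovalevskaya and Runge theorems follows Enciso and Peralta-Salas \cite{EP}, and the step with a single multipole is close in spirit to Gustafsson's density theorem for quadrature domains \cite{Gus}. The opening of charges into cavities is an analogue of the planar construction of hollow vortices by Chen, Walsh and Wheeler \cite{CWW}. We carry it out by a variational reduction of the type used in \cite{AB,PS}, treating the radius as a smooth parameter as in \cite{DLM}. The new ingredients are Theorem \ref{thm:C} and the way it is iterated.

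Our proof gives no estimate on the number of cavities. Also, Theorem \ref{thm:B} concerns cavities that shrink to a point. We do not know whether every shape can be approximated in the plane, or with $u=0$ on the whole boundary as in \cite{ABM}, when the cavities may spread over the domain.

\subsection{Plan of the paper.}
Theorem \ref{thm:C} is proved in Section \ref{sec:C}, apart from an explicit computation that is postponed to the Appendix. In Section \ref{sec:sub} we show that equilibria survive the replacement of particles by their models. Sections \ref{sec:A} and \ref{sec:B} contain the proofs of Theorems \ref{thm:A} and \ref{thm:B}.

\section{Proof of Theorem \ref{thm:C}: charges, rods and multipoles}\label{sec:C}

The constant in $G$ plays no role here, so in this section and in the Appendix we take $G=|x|^{-\gamma}$. A {\em slice} is a submanifold $\cS$ of the placements that is transversal to the orbits of the isometry group. We denote by $\pa_\cS W$ the gradient of $W$ along $\cS$, regarded as a function of the placement in $\cS$ and of the coefficients.

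\begin{lemma}\label{le:slice}
Every zero of $\pa_\cS W$ is a cluster, and it is rigid if $\pa_\cS W$ is a submersion there. Conversely, $\pa_\cS W$ is a submersion at a rigid cluster whenever $\cS$ is complementary to its orbit.
\end{lemma}

\begin{proof}
Since $W$ is invariant under isometries, its derivative along any Killing field vanishes identically. This gives the first claim, and shows that Killing fields induce flexes. By the symmetry of the Hessian, the cokernel of the differential of $\pa_\cS W$ then consists exactly of the flexes tangent to $\cS$.
\end{proof}

\subsection{Rods of order one.}
We start from a neutral cluster in the shape of a bipyramid, which is constructed in the Appendix.

\begin{proposition}\label{pro:bip}
There is a smooth family $\beta(Q)$, $|Q|\ll1$, of clusters of charges with $\sum m_j=Q$ and $\sum m_jx_j=0$. The cluster $\beta(0)$ is rigid, the family lies in a slice $\cS$ complementary to the orbit of $\beta(0)$, and at $Q=0$
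\[
\sum m_j\,x_j\otimes x_j={\rm diag}(1/2,1/2,-c_0,0,\dots,0),\qquad c_0>0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:C}-$(i)$]
We create a dipole moment by adding a weak, distant charge. By Lemma \ref{le:slice}, the family $\beta(Q)$ extends to a smooth family of states $\beta(Q,f)$ on $\cS$, with $\beta(Q,0)=\beta(Q)$ and $\pa_\cS W(\beta(Q,f))=f$. Let $Y$ be $\gamma n/2$ times the traceless part of the matrix above. Its smallest eigenvalue $Y_{33}$ is negative and simple. Set $\kappa_0=-nY_{33}/\gamma>0$ and
\[
V(\eta)=\kappa_0|\eta|^{-\gamma}+\langle Y\eta,\eta\rangle|\eta|^{-n-2}.
\]
Then $e_3$ is a nondegenerate critical point of $V$, with Hessian eigenvalues $2nY_{33}$ and $2(Y_{ii}-Y_{33})$, $i\neq3$.

To $\beta(\delta^2\kappa_0,\delta^3f)$ we add a charge $-\delta^2\kappa$ at $\eta/\delta$, with $(\kappa,\eta)$ near $(\kappa_0,e_3)$. By the multipole expansion, the potential felt by the new charge is $\delta^n(V(\eta)+O(\delta))$. The forces that it exerts on the others are $O(\delta^{n+1})$. After division by powers of $\delta$, the equilibrium equations on the slice $\cS\times\R^n$ therefore read
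\[
f+O(\delta^{n-2})=0,\qquad\na V(\eta)+O(\delta)=0,
\]
with remainders that are smooth up to $\delta=0$. For small $\delta>0$, the Implicit Function Theorem and Lemma \ref{le:slice} give rigid clusters depending smoothly on $\kappa$. Their total charge is $\delta^2(\kappa_0-\kappa+O(\delta))$ and their dipole moment is $-\delta\kappa e_3+O(\delta^2)\neq0$.

Fix $\delta$ and use the total charge $Q$, near $0$, as the parameter. After a rotation and a dilation of the positions, depending on $Q$, we get rigid clusters $\sigma_1(Q)$ with total charge $Q$ and dipole moment $e_1$. The model for $t_0+t_1\pa_1$ is $\sigma_1(t_0/t_1)$, with all the charges multiplied by $t_1$.
\end{proof}

\subsection{Rods of higher order.}

\begin{proof}[Proof of Theorem \ref{thm:C}-$(ii)$]
Write $l=j+1$ and $\kappa=\gamma+2j$. Let $p,p'$ be real numbers with
\[
p+p'=1,\qquad pp'=-\frac1{\kappa+1}.
\]
They are nonzero and different from $1/2$. Place the rod $T=\pa_e^j+p\,\pa_e^{j+1}$ at the origin, with $e=e_1$, and the rod $T'=(-1)^{j+1}(\pa_{e'}^j+p'\pa_{e'}^{j+1})$ at the point $e_1$, with $e'=-e_1$. These act on a function through its restriction to the axis, and
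\[
(T+T')(e^{sx_1})=s^j\big[1+ps-e^s(1-p's)\big]=(p'-\tfrac12)\,s^{l+1}+O(s^{l+2}).
\]
Hence $T+T'=(p'-\frac12)\pa_1^{l+1}$ on $H_{l+1}$. Up to a common factor, this is the required top part.

If the rods are at distance $d$, then $W$ is a nonzero multiple of
\[
d^{-\kappa}+(p+p')\,\kappa\,d^{-\kappa-1}+pp'\kappa(\kappa+1)\,d^{-\kappa-2}.
\]
When $p+p'=1$, the derivative at $d=1$ is $-\kappa(\kappa+2)[1+(\kappa+1)pp']$, which vanishes by our choice. All the other forces and torques vanish by axial symmetry, so we have a cluster.

The map sending the coefficients to $\pa_dW$ and to the moments $\mu(x_1^i)$, $i\leq l+1$, is a submersion. Indeed, the coefficients of $T$ control the moments with $i\leq l$. Keeping these equal to zero, we may vary $p$ with $p+p'=1$, which changes $\pa_dW$ to first order. We may also multiply both rods by a constant, which changes only the last moment. This yields the axial family $\sigma(\tau)$.

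It remains to prove rigidity. We use the slice described by $d$ and by the tilts $\alpha,\alpha'\in e_1^\perp$ of $e,e'$. By symmetry the tilts decouple from $d$ and from the coefficients, so it suffices to show that the Hessian in $(\alpha,\alpha')$ is invertible. To second order,
\[
\pa_e^k=\Big(1-\frac k2|\alpha|^2\Big)\pa_1^k+k\,\pa_\alpha\pa_1^{k-1}+\binom k2\pa_\alpha^2\pa_1^{k-2},
\]
and on the axis $\pa_\alpha^2G=-|\alpha|^2\pa_1^2G/(n-1)$. The term quadratic in $\alpha$ thus amounts to multiplying $\pa_1^k$ by $-\lambda_k|\alpha|^2/(2n-2)$, where $\lambda_k=k(k+\gamma)$. Hence the Hessian is a nonzero multiple of $A|\alpha|^2+2C\langle\alpha,\alpha'\rangle+A'|\alpha'|^2$ for some $C$. Since $\lambda_{j+1}-\lambda_j=\kappa+1$, we find
\[
A=\lambda_j(1+p'\kappa)+\lambda_{j+1}\big(p\kappa+pp'\kappa(\kappa+1)\big)=\lambda_j-p'\kappa(\kappa+1),
\]
and likewise $A'=\lambda_j-p\kappa(\kappa+1)$. As $0\leq\lambda_j<\kappa^2$,
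\[
AA'=\lambda_j\big(\lambda_j-\kappa(\kappa+1)\big)-\kappa^2(\kappa+1)<0 .
\]
Therefore $AA'-C^2\neq0$.
\end{proof}

\subsection{Multipoles.}

\begin{proof}[Proof of Theorem \ref{thm:C}-$(iii)$]
Fix the order $N$. Choose distinct points $x_1,\dots,x_K$ such that no nonzero element of $H_N$ vanishes at all of them, and any $K-1$ of them affinely span $\R^n$. Choose generic unit vectors $v_j$, and let $\ell_j$ be the line $z\mapsto x_j+zv_j$. Then $\langle v_i,v_j\rangle\neq0$, and for each $j$ the polynomials
\[
q_{ij}(z)=|x_j+zv_j-x_i|^2,\qquad i\neq j,
\]
have nonreal roots, no two of these polynomials having a root in common.

We define rods $T_j$ with placement $(x_j,v_j)$ inductively, writing $U_j=U_{T_j}$. We require that $T_j\neq0$, that its coefficients $t_0,\dots,t_N$ vanish, and that
\[
T_j(X\cdot\na U_i)=0\qquad\mbox{for all $i<j$ and all Killing fields $X$.}
\]
These are finitely many homogeneous linear conditions, so they can be met by a rod of sufficiently high order. By invariance,
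\begin{equation}\label{eq:newton}
T_j(X\cdot\na U_i)+T_i(X\cdot\na U_j)=0 .
\end{equation}
Thus no rod exerts a force or a torque on any other, and we have a cluster with $\mu=0$ on $H_N$.

Let now $\xi$ be a variation of the placements and let $P\in H_N$. Suppose that $\xi\cdot\pa_yW+\mu(P)$ has zero derivative with respect to every coefficient $t_k$, $k\geq0$, of every rod. {\em We claim that $P=0$ and that $\xi$ is induced by a single Killing field.}

Represent the variation of the $j$-th placement by a Killing field $X_j$. By \eqref{eq:newton} we have $\xi\cdot\pa_yW=\sum_{i<j}T_j((X_j-X_i)\cdot\na U_i)$, each term being symmetric in $i,j$. By analyticity, the assumption means that
\[
P+\sum_{i\neq j}(X_j-X_i)\cdot\na U_i=0\qquad\mbox{on }\ell_j .
\]
On $\ell_j$, the $i$-th summand is a polynomial times $q_{ij}^{-\gamma/2-l_i-1}$, where $l_i$ is the order of $T_i$, and it tends to zero at infinity. If $n$ is even, the summands are rational functions with disjoint sets of poles. If $n$ is odd, continuation around a root of $q_{ij}$ changes the sign of the $i$-th summand only. In both cases every summand vanishes on $\ell_j$, and so does $P$. Hence $P(x_j)=0$ for all $j$, and $P=0$.

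Put $X=X_j-X_i$. At a root of $q_{ij}$, the coefficient of the most singular power in $X\cdot\na U_i$ is a nonzero multiple of
\[
\langle v_i,x-x_i\rangle^{l_i}\,\langle X(x),x-x_i\rangle,\qquad x=x_j+zv_j .
\]
Since $\langle X(x),x-x_i\rangle=\langle X(x_i),x-x_i\rangle$, both brackets are real affine functions of $z$. The first is nonconstant, so it does not vanish at a nonreal point. The second must then vanish there, hence identically. This gives
\begin{equation}\label{eq:bars}
\langle X_j(x)-X_i(x_i),\,x-x_i\rangle=0\qquad\mbox{for all }x\in\ell_j,\ i\neq j .
\end{equation}
Taking $x=x_j$, we see that the velocities $X_j(x_j)$ preserve all mutual distances to first order. As the points affinely span $\R^n$, these velocities come from one Killing field, which we subtract. Then \eqref{eq:bars} says that $X_j(x)$ is orthogonal to all the vectors $x-x_i$, which span $\R^n$. So $X_j=0$ on $\ell_j$, and the claim is proved.

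The pairs $(\xi,P)$ form a finite dimensional space, so the claim remains true if we use only the coefficients with $k\leq L$, for some $L\geq\max l_i$. Let $\cS$ be a slice complementary to the orbit. We have shown that $(\pa_\cS W,\mu|_{H_N})$, as a function of the placements in $\cS$ and of these coefficients, vanishes and is a submersion at our cluster. Give every rod the same small coefficient $t_{L+1}\neq0$. The map still has a nearby zero at which it is a submersion. By Lemma \ref{le:slice} we obtain rigid clusters $\sigma(\tau)$ of rods of order $L+1$, with $\mu=\tau$ on $H_N$, for all small $\tau\in H_N^*$. For a general $\bar\tau$, take $\sigma(\tau/A)$ with $A$ large and multiply all the coefficients by $A$.
\end{proof}

\section{The substitution procedure}\label{sec:sub}

Let $\mathcal B$ be the dual of the Banach space of bounded harmonic functions on a ball $B$, and let $\Psi(w,\mu)$ be a smooth function on an open subset of $\R^d\times\mathcal B$. To a system of particles in $B$ we associate the energy
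\begin{equation}\label{eq:E}
\cE=W+\Psi(w,\mu).
\end{equation}
From now on the auxiliary variable $w$ is counted among the placements $y$. An {\em equilibrium} is a zero of $\pa_y\cE$. It is {\em regular} if $\pa_y\cE$ is a submersion there, as a function of $(y,c)$.

\begin{lemma}\label{le:morse}
Suppose that $f(y,c)$ is smooth, and that $\pa_yf$ vanishes and is a submersion at $(\bar y,\bar c)$. Then, for all but finitely many $t\in\R$, this point is a nondegenerate critical point of $f-\pa_cf(\bar y,\bar c)\cdot(c-\bar c)+\frac t2|c-\bar c|^2$.
\end{lemma}

\begin{proof}
The determinant of the Hessian is a polynomial in $t$. Let $(\xi,\zeta)$ be in the kernel for $t=\sqrt{-1}$. Pairing with the conjugate vector and taking imaginary parts gives $\zeta=0$. Then $D^2f(\xi,\cdot)=0$, so $\xi=0$ by assumption. Hence the polynomial is not zero.
\end{proof}

\begin{proposition}\label{pro:sub}
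Suppose that $\cE$ has a regular equilibrium $(\bar y,\bar c)$ made of multipoles or rods, each of which has a model. Let $\cE'$ be the energy \eqref{eq:E}, with the same $\Psi$, of the system formed by all the particles of these models.
\begin{itemize}
\item[$(i)$] There is a compact set $\cC$ of states of the new system with the following property. If $E$ is smooth near $\cC$, and $dE$ is sufficiently $C^1$-close to $d\cE'$ on $\cC$, then $\pa_yE$ has a zero in $\cC$.
\item[$(ii)$] If the models of all the rods are axial, then $\cE'$ has a regular equilibrium.
\end{itemize}
\end{proposition}

\begin{proof}
We describe the construction for one particle, of order $N$ and coefficient $\tau$, and perform it on all of them at once. Represent its placement by an isometry $g(y)$ depending smoothly on $y$. For a rod, we let the linear part of $g$ depend only on $e$. The model of a rod may also be spun around its axis by an element $\theta$ of the stabiliser $O(n-1)$ of $e_1$. Let $\Theta$ be the product of these groups over all the rods. In case $(ii)$ we take $\Theta$ to be trivial instead.

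Use local coordinates for the states of the model, and let $\eta=(\eta',\eta'')$. Here $\eta'$ is a variation of the placements in a fixed complement to the orbit of $\sigma(\bar\tau^{\rm top})$, and $\eta''$ is a variation of the coefficients. For small $\delta>0$ set
\[
\tau^\delta=\sum_k\delta^{N-k}\tau_k,\qquad\epsilon=\delta^{N+\gamma/2}.
\]
Take the state $\sigma(\tau^\delta)+\epsilon\eta$, and replace each of its particles $T$ by
\[
f\longmapsto\delta^{-N}\,T\big(f\circ g(y)\circ\theta(\delta\,\cdot)\big).
\]
Leaving $w$ unchanged, we get a state $\Phi_\delta(z,\theta)$ of the new system. The variable $z=(y,c,\eta)$ ranges over a small closed ball $\mathcal Z$ centred at $\bar z=(\bar y,\bar c,0)$.

The new coefficients depend only on $(c,\eta'')$. For fixed $(c,\eta'')$, the map from $(y,\theta,\eta')$ to the new placements is a submersion, since $g(y)\theta$ provides the directions of the orbit of $\sigma(\bar\tau^{\rm top})$ and $\eta'$ provides a complement. An axial model is fixed by $O(n-1)$, so for it $\theta$ is not needed. Consequently, for any functions $E$ and $R(c,\eta'')$,
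\begin{equation}\label{eq:crit}
\mbox{$\Phi_\delta$ maps critical points of $E\circ\Phi_\delta+R$ to zeros of $\pa_yE$.}
\end{equation}

By Taylor's formula and the definition of a model, the rescaled cluster acts on a harmonic function $f$ as
\[
\tau(f\circ g\circ\theta)+O(\delta)+O(\delta^{-N}\epsilon)=\tau(f\circ g)+O(\delta^{1/2}).
\]
This holds together with all derivatives in $(z,\theta)$, uniformly for $f$ bounded on a fixed neighbourhood of the particle. Hence $\Psi$, plus the interaction between different clusters, converges smoothly to $\cE(y,c)$. By homogeneity, the internal energy of the rescaled cluster is $\epsilon^{-2}W(\sigma(\tau^\delta)+\epsilon\eta)$. Define
\begin{multline*}
R_\delta=-\pa_c\cE(\bar y,\bar c)\cdot(c-\bar c)+\frac t2|c-\bar c|^2\\
+\sum\Big\{\frac t2|\eta''|^2-\epsilon^{-2}W(\sigma(\tau^\delta))-\epsilon^{-1}\pa_cW(\sigma(\tau^\delta))\cdot\eta''\Big\},
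\end{multline*}
where the sum runs over the original particles. Since $\pa_yW=0$ at $\sigma(\tau^\delta)$, the functions $\cF_\delta=\cE'\circ\Phi_\delta+R_\delta$ converge smoothly on $\mathcal Z\times\Theta$ to
\[
\cF_0=\cE-\pa_c\cE(\bar y,\bar c)\cdot(c-\bar c)+\frac t2|c-\bar c|^2+\frac12\sum\Big\{D^2W_{\sigma(\tau^{\rm top})}(\eta,\eta)+t|\eta''|^2\Big\}.
\]
This limit does not depend on $\theta$. By Lemmas \ref{le:slice} and \ref{le:morse}, we can choose $t$ so that $\bar z$ is a nondegenerate critical point of $\cF_0$.

Fix a small $\delta$ and let $\cC=\Phi_\delta(\mathcal Z\times\Theta)$. If $dE$ is $C^1$-close to $d\cE'$, then for each $\theta$ the function $\cF=E\circ\Phi_\delta+R_\delta$ has a unique critical point $z(\theta)$ in the variable $z$ near $\bar z$. It is nondegenerate and smooth in $\theta$. A minimum of $\theta\mapsto\cF(z(\theta),\theta)$ on the compact manifold $\Theta$ gives a critical point of $\cF$ in all the variables, and $(i)$ follows from \eqref{eq:crit}.

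In case $(ii)$, take $E=\cE'$. The critical point is nondegenerate, so $(\pa_y\cF_\delta,\pa_{\eta'}\cF_\delta)$ is a submersion there. This vector is the image of $\pa_y\cE'\circ\Phi_\delta$ under an injective linear map, so $\pa_y\cE'$ is a submersion as well.
\end{proof}

\section{Proof of Theorem \ref{thm:A}: from one multipole to many cavities}\label{sec:A}

After a perturbation that is small in $C^\infty$, we may assume that $\Gamma=\pa D$ is real analytic and that no nonzero Killing field is tangent to it. Indeed, the second property is obtained by tilting finitely many tangent planes, and it is $C^1$-open. Let $\cK$ be the space of the functions $X\cdot\nu$ on $\Gamma$, with $X$ a Killing field, and let $x_0$ be the centre of $B$. Fix $\alpha\in(0,1)$. For small $v\in C^{k,\alpha}(\Gamma)$, we denote by $\Gamma_v$ the normal graph of $v$ and by $D_v$ the domain that it bounds.

\subsection{A finite dimensional reduction.}
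The Cauchy--Kovalevskaya Theorem gives a solution of $\Delta u_*=-n$ near the closure of a thin tubular neighbourhood $\cN$ of $\Gamma$, with $u_*=a$ and $\pa_\nu u_*=b$ on $\Gamma$. We take $\overline\cN\cap\overline B=\emptyset$ and set $U_*=u_*+|x|^2/2$.

Given a bounded harmonic function $U$ on $\cN$, let $u=U+h$, where $\Delta h=-n$ in $D_v$ and $u=a$ on $\Gamma_v$. Define $F(v,U)\in C^{k-1,\alpha}(\Gamma)$ by
\[
\int_\Gamma F(v,U)\,\zeta=\frac12\int_{\Gamma_v}\big(|\na u|^2-b^2\big)\,V_\zeta ,
\]
where $V_\zeta$ is the normal speed of $\Gamma_v$ induced by a variation $\zeta$ of $v$. Thus $F$ is $|\na u|^2-b^2$ times a positive factor. It is a smooth map, it vanishes at $(0,U_*)$, and it does not change if a function harmonic in $D\cup\cN$ is added to $U$. If $\Lambda_D$ is the Dirichlet-to-Neumann operator of $D$, the derivatives at $(0,U_*)$ are
\[
L\zeta:=\pa_vF[\zeta]=-b\,\Lambda_D(b\zeta)+b\,(\pa^2_\nu u_*)\,\zeta,\qquad\pa_UF[U]=b\,(\pa_\nu U-\Lambda_DU).
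\]

The operator $L$ is self-adjoint, elliptic of order one and bounded from above. Let $Z$ be the finite dimensional space spanned by $\cK$ and by the eigenfunctions of $L$ with nonnegative eigenvalue. Let $\Pi$ be the $L^2$-orthogonal projection onto $Z^\perp$. Then $\Pi L$ is injective and of index zero on $Z^\perp$, hence an isomorphism between the corresponding H\"older spaces. For $(w,U)$ in a neighbourhood $\cO$ of $(0,U_*)$, with $w\in Z$, we can therefore find a unique small $v=v(w,U)\in w+Z^\perp$ such that
\[
f(w,U):=F(v(w,U),U)\in Z .
\]

Write $Z=\cK\oplus Z'$. A Killing field $X$ moves $\Gamma_v$ and so induces a variation $\zeta_X(v)$ of $v$, with $\zeta_X(0)=X\cdot\nu$. We take $\cO$ so small that, throughout $\cO$, the function $v$ is as small as the theorem requires, $\pa_\nu u$ has the sign of $b$, the operator $\Pi\,\pa_vF$ is invertible on $Z^\perp$, and
\begin{equation}\label{eq:pair}
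(\phi,(w',X))\longmapsto\int_\Gamma\phi\,\big(w'+\zeta_X(v)\big)\quad\mbox{is nondegenerate,}
\end{equation}
as a pairing between $\phi\in Z$ and pairs formed by $w'\in Z'$ and a Killing field $X$.

\subsection{An equilibrium with a single multipole.}
We use the harmonic Runge Theorem \cite[\S2.6]{AG}. It states that, if $A$ is a compact subset of an open set $O$ and every bounded component of $\R^n\setminus A$ meets $\R^n\setminus O$, then functions harmonic near $A$ are uniform limits on $A$ of functions harmonic in $O$.

Let $A$ be a thin closed tubular neighbourhood of $\Gamma$, so that $D\setminus A$ is connected. Let $O$ be $\R^n$ minus $x_0$ and minus one point in each of the other bounded components of $\R^n\setminus A$. Truncating the Laurent expansion at $x_0$, we see that a function harmonic near $A$ is a uniform limit on $A$ of functions
\begin{equation}\label{eq:runge}
U_\mu+H,\qquad\mbox{$\mu$ a multipole at $x_0$,\quad $H$ harmonic near $D\cup A$.}
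\end{equation}

\begin{lemma}\label{le:multi}
There are a multipole $\mu_0$ at $x_0$, of some order $N$, and a function $H_0$ harmonic near $D\cup\overline\cN$, such that $(0,U_{\mu_0}+H_0)\in\cO$ is a zero of $f$, and the derivative of $f$ there with respect to the coefficient of $\mu_0$ is onto $Z$.
\end{lemma}

\begin{proof}
If $\phi$ is analytic on $\Gamma$, there is a harmonic function $U$ near $\Gamma$ with Cauchy data $(0,\phi/b)$, and then $b(\pa_\nu U-\Lambda_DU)=\phi$. By \eqref{eq:runge}, the closure of the set of the $\pa_UF[U_\mu]$ thus contains all smooth functions, and in particular $Z$. At $(0,U_*)$, the map $\pa_Uf$ is $\pa_UF$ followed by the continuous projection onto $Z$ along $L(Z^\perp)$. Hence, for some $N_0$, it maps the potentials of the multipoles of order $N_0$ onto $Z$.

By the Implicit Function Theorem, for every $U$ close to $U_*$ there is a small multipole $\mu'$ of order $N_0$ with $f(0,U+U_{\mu'})=0$, and the surjectivity persists. It remains to choose $U$ of the form \eqref{eq:runge}.
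\end{proof}

We now introduce the energy. Let $u_v$ solve $\Delta u_v=-n$ in $D_v$ with $u_v=a$ on $\Gamma_v$. For $\mu\in\mathcal B$, let $h_{v,\mu}$ be harmonic in $D_v$ and equal to $-U_\mu$ on $\Gamma_v$, so that $u=u_v+U_\mu+h_{v,\mu}$. Let $\mathcal V(v)$ be the sum of the signed volumes swept by the components of $\Gamma$, each weighted by the corresponding constant $b^2/2+na$. Set
\[
J(v,\mu)=\mu\Big(u_v+\frac12h_{v,\mu}\Big)-\int_{D_v}\Big(\frac12|\na u_v|^2-nu_v\Big)-\mathcal V(v).
\]
Put $g=U_\mu+h_{v,\mu}$, so that $\mu(\phi)=-\int_{\Gamma_v}\phi\,\pa_\nu g$ for $\phi$ harmonic. The shape derivatives of $u_v$ and $h_{v,\mu}$ are harmonic, with boundary values $-V_\zeta\pa_\nu u_v$ and $-V_\zeta\pa_\nu g$. Together with Hadamard's formula and the symmetry of the Green function, this gives
\begin{equation}\label{eq:dJ}
\pa_vJ[\zeta]=\int_\Gamma F(v,U_\mu)\,\zeta,\qquad\pa_\mu J[\mu']=\mu'(u-U_\mu).
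\end{equation}
We shall apply Section \ref{sec:sub} with
\[
\Psi(w,\mu)=J\big(v(w,U_\mu+H_0),\mu\big),\qquad w\in Z',\quad(w,U_\mu+H_0)\in\cO .
\]
Since $f\in Z$, we have $\pa_w\Psi[w']=\int_\Gamma fw'$ and $\pa_\mu\Psi=\pa_\mu J$.

\begin{proposition}\label{pro:top}
For the system made of a single multipole of order $N$, the state $(w,\mu)=(0,\mu_0)$ is a regular equilibrium.
\end{proposition}

\begin{proof}
Here $\cE=\Psi$. The function $J$ is unchanged when $\Gamma_v$ and $\mu$ are moved by the same isometry. So the derivative of $\Psi$, when the multipole alone is moved along $X$, equals $-\int_\Gamma f\,\zeta_X(v)$. By \eqref{eq:pair}, $\pa_y\cE$ is the image of $f$ under an invertible linear map. The conclusion follows from Lemma \ref{le:multi}.
\end{proof}

\subsection{Opening the cavities.}
If $\Delta u=-n$, the tensor
\[
S=\na u\otimes\na u+\Big(nu-\frac12|\na u|^2\Big){\rm Id}
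\]
is divergence free, and $S\nu=(\frac12|\na u|^2+nu)\nu$ along any hypersurface on which $u$ is constant.

\begin{proposition}\label{pro:holes}
Let $\cC$ be a compact set of states $(w,x,m)$ of a system of charges, with energy $\cE$. For small $r>0$ there are smooth functions $\cE_r$ near $\cC$ such that $d\cE_r\to d\cE$ in $C^1$ as $r\to0$. Moreover, every zero of $(\pa_w\cE_r,\pa_x\cE_r)$ in $\cC$ yields a domain as in Theorem \ref{thm:A}.
\end{proposition}

\begin{proof}
For small $\varphi_j\in C^{k,\alpha}(\Sph^{n-1})$ orthogonal to the affine functions, let
\[
B_j=\{\rho\theta:\ \theta\in\Sph^{n-1},\ \rho\geq0,\ \rho^n<1+\varphi_j(\theta)\},\qquad\omega_j=x_j+rB_j .
\]
Denote by $\mathrm n$ the exterior normal of these sets. Let $M_r$ be the minimum of
\[
\int_{D_v}\Big(\frac12|\na u|^2-nu\Big)-\sum_jm_j\,u|_{\omega_j}
\]
among the $u\in H^1(D_v)$ that equal $a$ on $\Gamma_v$ and are constant on each $\omega_j$. The minimiser $u$ is characterised by $\Delta u=-n$ outside the cavities and $\int_{\pa\omega_j}\pa_{\mathrm n}u=-m_j-n|\omega_j|$. Set
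\[
I_r(v,\varphi,x,m)=-M_r-\mathcal V(v)-\frac12\sum_jm_j^2\,G(r).
\]
By Hadamard's formula, $\pa_vI_r[\zeta]=\int_\Gamma F_r\zeta$, where $F_r$ is defined like $F$ using this $u$. If $\pa\omega_j$ moves with normal speed $V$, then $I_r$ varies at the rate $-\frac12\int_{\pa\omega_j}|\na u|^2V$. In particular, for a fixed small $\rho_0$,
\begin{equation}\label{eq:dI}
\pa_{x_j}I_r=-\frac12\int_{\pa\omega_j}|\na u|^2\,\mathrm n=-\int_{\pa B(x_j,\rho_0)}S\,\mathrm n,\qquad
\pa_{m_j}I_r=u|_{\omega_j}-m_jG(r).
\end{equation}

{\em Step 1: smoothness up to $r=0$.} We look for $u$ in the form
\[
u=h+\sum_jr^{-\gamma}\psi_j\Big(\frac{\cdot-x_j}r\Big).
\]
Here $\Delta h=-n$ in $D_v$, while $\psi_j$ is harmonic outside $B_j$, decays at infinity and satisfies $\int_{\pa B_j}\pa_{\mathrm n}\psi_j=-m_j$. Let $h_j$ be $u$ minus the $j$-th term of the sum. The boundary conditions are $u=a$ on $\Gamma_v$ and
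\begin{equation}\label{eq:psi}
\psi_j(z)-A_j=-r^\gamma\big[h_j(x_j+rz)-h_j(x_j)\big]\qquad\mbox{on }\pa B_j,
\end{equation}
where the constant $A_j$ is determined by the flux of $\psi_j$.

If $\psi_j^*$ is the Kelvin transform of $\psi_j$, then $r^{-\gamma}\psi_j(z/r)=|z|^{-\gamma}\psi_j^*(rz/|z|^2)$. Away from $z=0$ this is smooth in $r$ across $r=0$, where it equals $m_jG(z)$. So the boundary conditions form an affine system for the boundary values of $h$ and of $\psi_j-A_j$, depending smoothly on $(v,\varphi,x,m,r)$. At $r=0$ the system is triangular, with the identity on the diagonal. Thus $h$, $\psi_j$ and $A_j$ are smooth in all the parameters up to $r=0$. For $r=0$, the function $u$ is the one associated above with $\mu=\sum m_j\delta_{x_j}$.

{\em Step 2: the shapes.} We solve for $v\in w+Z^\perp$ and $\varphi$ the equations
\begin{equation}\label{eq:shape}
F_r\in Z,\qquad r^{2n-2}|\na u|^2\big|_{\pa\omega_j}\ \mbox{ is an affine function of }\theta .
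\end{equation}
Note that $r^{n-1}\na u=\na\psi_j+r^{n-1}\na h_j$. At $r=0$ the equations decouple, and they are solved by $v=v(w,U_\mu+H_0)$ and $\varphi=0$, with $\psi_j=m_jG$. If the unit sphere is moved by a spherical harmonic $\zeta$ of degree $i\geq1$, then $\psi_j$ varies by $\gamma m_jG(1)|z|^{-\gamma-i}\zeta$. The relative variation of $|\na\psi_j|$ on the boundary is therefore
\[
(\gamma+i)\zeta-(n-1)\zeta=(i-1)\zeta .
\]
This first order elliptic operator is invertible on the harmonics of degree $i\geq2$. The Implicit Function Theorem thus solves \eqref{eq:shape} near $\cC$, smoothly in $(w,x,m,r)$ up to $r=0$. The right-hand side of \eqref{eq:psi} is $r^{n-1}$ times a smooth function. Hence the same is true of $\varphi_j$ and of $A_j-m_jG(1)$.

{\em Step 3: the reduced energy.} Let $\cE_r(w,x,m)$ be the value of $I_r$ on this solution. A variation $\dot\varphi_j$ gives $Vd\sigma=r^n\dot\varphi_j\,d\theta/n$. So \eqref{eq:shape} says that $I_r$ is stationary in $\varphi$ and in the $Z^\perp$-component of $v$. It follows that $d\cE_r$ is given by $\pa_w\cE_r[w']=\int_\Gamma F_rw'$ and by \eqref{eq:dI}, where
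\[
u|_{\omega_j}-m_jG(r)=r^{-\gamma}\big(A_j-m_jG(1)\big)+h_j(x_j).
\]
All these expressions are smooth up to $r=0$. There they equal $\int_\Gamma fw'$, $m_j\na h_j(x_j)$ and $h_j(x_j)$ respectively, the second value being found by letting $\rho_0\to0$. By \eqref{eq:dJ}, these are the derivatives of $\cE$.

{\em Step 4: critical points.} By \eqref{eq:shape}, $|\na u|^2=c_j+\langle\lambda_j,\theta\rangle$ on $\pa\omega_j$, for some $c_j\in\R$ and $\lambda_j\in\R^n$. If $\pa_{x_j}\cE_r=0$, then $\int_{\pa B_j}\langle\lambda_j,\theta\rangle\,\mathrm n=0$. Since $B_j$ is almost round, $\lambda_j=0$. So $u$ and $\pa_{\mathrm n}u$ are constant on each $\pa\omega_j$.

Now integrate ${\rm div}(SX)=0$ over $\Om=D_v\setminus\bigcup\overline\omega_j$, where $X$ is a Killing field. As $X\cdot\nu$ has zero integral on every closed hypersurface, we obtain
\[
\int_\Gamma F_r\,\zeta_X(v)=\frac12\int_{\Gamma_v}\big(|\na u|^2-b^2\big)X\cdot\nu=0 .
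\]
If also $\pa_w\cE_r=0$, then $F_r=0$ by \eqref{eq:pair}, which persists for small $r$. Hence $\pa_\nu u=b$ on $\Gamma_v$, and $u$ solves \eqref{eq:prob}. Finally, $\na u\neq0$ on $\pa\Om$, so $\pa\Om$ is real analytic by \cite{KN}.
\end{proof}

\subsection{Conclusion.}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Proposition \ref{pro:top} provides a regular equilibrium with one multipole. By Theorem \ref{thm:C}-$(iii)$ and Proposition \ref{pro:sub}-$(ii)$, there is a regular equilibrium made of rods of a common order. By Theorem \ref{thm:C}-$(ii)$ and Proposition \ref{pro:sub}-$(ii)$, this order can be lowered by one as long as it is at least two. After finitely many steps we have a regular equilibrium made of rods of order one.

Theorem \ref{thm:C}-$(i)$ and Proposition \ref{pro:sub}-$(i)$ now give a compact set $\cC$ of states of a system of charges. For small $r$, the function $E=\cE_r$ of Proposition \ref{pro:holes} is admissible in Proposition \ref{pro:sub}-$(i)$. Hence $(\pa_w\cE_r,\pa_x\cE_r)$ has a zero in $\cC$, and this zero yields the required domain.
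\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

The planar case rests on an estimate that does not depend on the cavities.

\begin{proposition}\label{pro:weak}
Let $u$ solve \eqref{eq:prob} in a planar domain $\Om=D\setminus\bigcup\overline\omega_j$, with $u=0$ and $\pa_\nu u=b$ on $\pa D$. Extend $u$ continuously to $\R^2$, by constants. Then there is a universal constant $C$ such that, for every measurable set $A$,
\[
\int_A|\na u|\leq C\,|A|^{1/2}\big(b^2|D|+|D|^2\big)^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $b_j$ be the Neumann constant on $\pa\omega_j$, and set
\[
P=2u+\frac12\sum_jb_j^2\chi_{\omega_j}-\frac12b^2\chi_D .
\]
The compactly supported tensor $\na u\otimes\na u+(P-\frac12|\na u|^2){\rm Id}$ is divergence free away from $\pa\Om$, and its normal component does not jump across $\pa\Om$. So it is divergence free in $\R^2$. Testing with the position vector gives $\int P=0$, whence
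\begin{equation}\label{eq:P}
\|P\|_{L^1}=2\int P_-\leq4\|u\|_{L^1}+b^2|D| .
\end{equation}
In complex notation the conservation law reads $2\pa_{\bar z}(u_z^2)=-\pa_zP$. Thus $-2u_z^2$ is the Beurling transform of $P$. This operator is of weak type $(1,1)$ \cite[Chapter 4]{AIM}, so $|\{|\na u|^2>t\}|\leq C\|P\|_{L^1}/t$. Integrating the distribution function, we get
\[
\int_A|\na u|\leq C|A|^{1/2}\|P\|_{L^1}^{1/2}.
\]
By the Sobolev inequality, $\|u\|_{L^1}\leq C|D|^{1/2}\|\na u\|_{L^1}\leq C|D|\,\|P\|_{L^1}^{1/2}$. Inserting this in \eqref{eq:P} gives $\|P\|_{L^1}\leq C(b^2|D|+|D|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $n=2$, the $u_k$ are bounded in $W^{1,1}$ by Proposition \ref{pro:weak}. Suppose instead that they are uniformly bounded from below. Then they are also uniformly bounded on each small sphere $\pa B(x_0,\rho)$. Otherwise, by Harnack's inequality, their minimum on that sphere would diverge along a subsequence. Comparison with the capacitary potential of $B(x_0,\rho)$ in $D_k$ would then give $b\,|\pa D_k|\to-\infty$, which is absurd.

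In both cases, elliptic estimates give a subsequence that converges in $C^2$ away from $x_0$, up to the boundary. The limit $u$ solves $\Delta u=-n$ in $D\setminus\{x_0\}$, with $u=0$ and $\pa_\nu u=b$ on $\pa D$. If $u$ is bounded from below, B\^ocher's Theorem shows that its singularity is a multiple of the fundamental solution. If $n=2$, Proposition \ref{pro:weak} and the mean value property of $\na u$ give $|\na u|\leq C/|x-x_0|$ near $x_0$, and the same conclusion holds. The analyticity of $\pa D$ follows from \cite{KN}.
\end{proof}

\renewcommand{\theequation}{A-\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix: a rigid neutral bipyramid}

Here we prove Proposition \ref{pro:bip}.

\subsection*{Choice of the polygon.}
For $K\geq6$ let $\theta_j=2\pi j/K$, $d(\theta)=2\sin(\theta/2)$ and $\langle f\rangle=\frac1K\sum_{j=1}^{K-1}f(\theta_j)$. Set
\[
\lambda_k=\big\langle(1-\cos k\theta)\,d^{-n}\big\rangle,\qquad s=\lambda_1=\tfrac12\langle d^{-\gamma}\rangle,\qquad\Lambda=\frac4K\cos^2\Big(\frac\pi K\Big)\,d(\theta_1)^{-\gamma}.
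\]
Keeping only the terms $j=1$ and $j=K-1$, we see that $\lambda_k\geq\Lambda$ for $2\leq k\leq K-2$. We choose $K$ so that
\begin{equation}\label{eq:K}
\frac2{1+2^{n/2}}<s<1,\qquad s\neq(3/4)^{n/2},\qquad\Lambda>\max\big\{s,\ 2^{1-n/4}(1-s)\big\}.
\end{equation}
For $n\leq6$ the following choices work (the entries are truncated).
\[
\begin{array}{c|c|c|c|c|c|c}
n&K&s&2/(1+2^{n/2})&(3/4)^{n/2}&\Lambda&2^{1-n/4}(1-s)\\\hline
3&31&0.566&0.522&0.649&0.631&0.515\\
4&12&0.496&0.400&0.562&1.160&0.503\\
5&8&0.350&0.300&0.487&0.951&0.546\\
6&8&0.410&0.222&0.421&1.243&0.417
\end{array}
\]
For $n\geq7$ take $K=6$. Then $\Lambda=1/2$ and $s=(2+2\cdot3^{-\gamma/2}+2^{-\gamma})/12\in(1/6,0.18)$. Moreover $2/(1+2^{n/2})<0.163$ and $2^{1-n/4}\cdot\frac56<0.496$. Finally, $(3/4)^{n/2}$ lies in $(1/6,0.18)$ only for $n=12$, where it exceeds $0.177$ while $s<0.168$.

\subsection*{The equilibrium.}
In $\R^3\subset\R^n$, put charges $1/K$ at the points $(\cos\theta_j,\sin\theta_j,0)$ of the {\em ring}, charges $M/2$ at the {\em poles} $\pm he_3$, and a charge $m$ at the {\em centre} $0$. Let
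\[
t=\frac{h^2}{1+h^2},\qquad p=(1-t)^{n/2},\qquad q=t^{n/2}.
\]
This state is a cluster with total charge $Q$ exactly when
\begin{equation}\label{eq:bip}
s+m+Mp=0,\qquad q+m+2^{-n}M=0,\qquad1+m+M=Q .
\end{equation}
For $Q=0$ the system is solvable if and only if
\begin{equation}\label{eq:h}
(1-p)(1-q)=(1-s)(1-2^{-n}).
\end{equation}
The logarithm of the left-hand side is strictly concave in $t$ and symmetric about $t=1/2$. So for $h>1$ the left-hand side decreases, with negative derivative, from $(1-2^{-n/2})^2$ to $0$. By the first condition in \eqref{eq:K}, equation \eqref{eq:h} has a solution $h>1$. Then $p<2^{-n/2}<q$ and
\[
M=-\frac{1-s}{1-p}=-\frac{1-q}{1-2^{-n}}\in(-1,0),\qquad m=-1-M\neq0 .
\]
The Jacobian of \eqref{eq:bip} in $(m,M,h)$ is, up to sign, the derivative of $(1-p)(1-q)$, which is not zero. This gives the family $\beta(Q)$. Along it only the poles move, and they move orthogonally to the orbit. The second moments are as stated, with $c_0=|M|h^2$.

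\subsection*{Rigidity.}
Let $A(x)=|x|^{-n}{\rm Id}-n|x|^{-n-2}x\otimes x$. Differentiating in the positions and in the charges, and using the equilibrium, we find that a flex $\xi$ satisfies at every $x_j$
\begin{align}
\sum_{i\neq j}m_i\,A(x_j-x_i)(\xi_j-\xi_i)&=0,\label{eq:F}\\
\sum_{i\neq j}m_i\,|x_j-x_i|^{-n}\langle x_j-x_i,\xi_i\rangle&=0.\label{eq:V}
\end{align}
After a translation, $\xi=0$ at the centre. By symmetry we may treat separately the components normal to $\R^3$, the odd and even parts under $x_3\mapsto-x_3$, and the Fourier modes $k$ modulo $K$. The poles are fixed unless $k=0,\pm1$.

\smallskip
{\em 1. Components normal to $\R^3$.} For $2\leq k\leq K-2$, equation \eqref{eq:F} on the ring has the coefficient $\lambda_k-s>0$, so $\xi=0$. The modes $\pm1$ and the odd mode $0$ are rotations. In the even mode $0$, let the ring move by $\rho$ and the poles by $\sigma$. Equation \eqref{eq:F} at the centre and on the ring gives
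\[
\rho+Mh^{-n}\sigma=0,\qquad s\rho+Mp\sigma=0,
\]
so $(s-q)\rho=0$. If $s=q$, then \eqref{eq:h} forces $p=2^{-n}$ and $s=(3/4)^{n/2}$, against \eqref{eq:K}. Hence $\rho=\sigma=0$.

\smallskip
{\em 2. Odd flexes in $\R^3$.} The ring moves vertically. For $2\leq k\leq K-2$, equation \eqref{eq:F} on the ring has the coefficient $\lambda_k-s-nMpt>0$.

For $k=\pm1$, we subtract a rotation so that the ring is fixed. The poles move by $\pm\sigma\in\R^2$. The vertical component of \eqref{eq:F} on the ring is a nonzero multiple of $\langle x_j,\sigma\rangle$, so $\sigma=0$.

For $k=0$, let the ring move by $\rho e_3$ and the poles by $\sigma e_3$. Then \eqref{eq:V} at a pole and \eqref{eq:F} at the centre give $q\rho+2^{-n}M\sigma=0$ and $\rho=(n-1)Mh^{-n}\sigma$. Hence $\rho=\sigma=0$.

\smallskip
{\em 3. Even flexes in $\R^3$ with $k=0$.} Up to a rotation, the ring and the pair of poles are dilated. Equation \eqref{eq:F} on the ring is the derivative of the first equation in \eqref{eq:bip}, and it shows that the two rates of dilation have a common value $\rho$. Then \eqref{eq:V} at the centre gives $(1+Mh^{-\gamma})\rho=0$. Since $|M|<1<h$, we get $\rho=0$.

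\smallskip
{\em 4. Even flexes in $\R^3$ with $k=\pm1$.} By dihedral symmetry we may assume that the ring moves by $\rho e_1-\omega\sin\theta\,e_\theta$ and the poles by $\sigma e_1$. Let $s'=\langle\sin^2\theta\,d^{-n}\rangle<2s$. Equation \eqref{eq:V} at $e_1$ and the tangential component of \eqref{eq:F} on the ring read
\[
s\rho+Mp\sigma+s'\omega=0,\qquad s\rho+Mp\sigma+\Big(s+\frac\gamma2s'\Big)\omega=0 .
\]
In the second equation we used $-\big\langle(1-\cos\theta)\,(\sin\theta\,d^{-n})'\big\rangle=s+\gamma s'/2$. Subtracting, we find $\omega=0$. Now \eqref{eq:F} at the centre gives $Mh^{-n}\sigma=\gamma\rho/2$. Hence $(s+\gamma q/2)\rho=0$, and $\rho=\sigma=0$.

\smallskip
{\em 5. Even flexes in $\R^3$ with $2\leq k\leq K-2$.} Describe the ring by its angles and by the logarithms $\rho_j$ of its radii. We show that, in this mode, the Hessian of $W$ is positive on the angular variations and negative on the radial ones. It is then nondegenerate, and $\xi=0$.

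Positivity follows from the strict convexity of $d^{-\gamma}$ on $(0,2\pi)$. For radial variations, up to a constant,
\[
W=\frac1{K^2}\sum_{i<j}e^{-\gamma(\rho_i+\rho_j)/2}\big(d(\theta_j-\theta_i)^2+2\cosh(\rho_i-\rho_j)-2\big)^{-\gamma/2}+\frac1K\sum_jV(\rho_j),
\]
where $V(\rho)=me^{-\gamma\rho}+M(e^{2\rho}+h^2)^{-\gamma/2}$. Normalise $\frac1K\sum\rho_j^2=1$. Since $(\rho_i+\rho_j)^2\leq2\rho_i^2+2\rho_j^2$, the second variation of the first sum is at most $\gamma^2s-\gamma\lambda_k$. By \eqref{eq:bip}, that of the second is $V''(0)=-\gamma^2s+\gamma n|M|pt$. Finally,
\[
nt=n(1-p^{2/n})\leq2\log(1/p)\leq2(1-p)/\sqrt p,
\]
and so $n|M|pt\leq2(1-s)\sqrt p<2^{1-n/4}(1-s)<\Lambda\leq\lambda_k$. The second variation is therefore negative.

\smallskip
Thus every flex is induced by a Killing field, and Proposition \ref{pro:bip} is proved.\qed

\end{document}
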